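\documentclass[a4paper]{article}

\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist{noitemsep}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue}

\numberwithin{equation}{section}
\newtheorem{counter}{Counter}[section]
\newtheorem{definition}[counter]{Definition}
\newtheorem{theorem}[counter]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[counter]{Lemma}
\newtheorem{corollary}[counter]{Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem{proposition}[counter]{Proposition}
\newtheorem{remark}[counter]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
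\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\flip}{flip}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SkAlg}{SkAlg}

\title{Quantum traces and the skein--cluster isomorphism in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that skein theory and cluster quantisation produce the same quantum character variety at generic $q$, for every simple group $G$ and every triangulable marked surface. We construct a quantum trace from the $G$-skein algebra to each quantum cluster chart of Goncharov and Shen, show that it commutes with mutations, and determine its image.

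Once the boundary arcs are inverted and the eigenvalues of the monodromies around the punctures are adjoined, the skein algebra is the whole quantum universal Laurent ring. In particular, the skein algebra of a punctured surface is the ring of Weyl group invariants in its cluster quantisation.
\end{abstract}

\tableofcontents

\section{Introduction}

The character variety of a surface has two well-developed quantisations. The first is built from the ribbon category $\Rep_qG$. It is the skein algebra, or equivalently the moduli algebra of \cite{AGS}, or the endomorphism algebra of the distinguished object in factorisation homology \cite{BBJ,Cooke}. The second is due to Fock--Goncharov \cite{FG06a,FG09} and Goncharov--Shen \cite{GS}. It starts from an atlas of tori on a moduli space of framed local systems, replaces each by a quantum torus, and keeps the elements which are Laurent polynomials in every chart. The first quantisation is local and extends to 3-manifolds, while the second comes with explicit coordinates and unitary representations. It has long been expected that they agree.

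Parabolic defects were introduced in \cite{JLSS,BJ} in part to explain why they should. Brown, G\'omez Garc\'ia, Jordan and Vancraeynest \cite{BGJV} show, for any reductive group, that inverting an arc between two $T$-regions amounts to inserting a Weyl defect. They propose this as a route to quantum cluster charts, and carry out the comparison for $\SL_3$ and the triangle.

Our goal is to make the comparison for all simple groups and all surfaces. Let $G$ be simply connected and let $\Sigma$ be a marked surface, with or without boundary and with any number $n$ of punctures. We write $\cS(\Sigma)$ for its internal skein algebra with a $G$-gate on each boundary interval, and $\A(\Sigma)\subset\cS(\Sigma)$ for the algebra in which each gate lies in a $T$-region behind a parabolic defect. Without boundary, both are the ordinary skein algebra. We write $\LL(\Sigma)$ for the quantum universal Laurent ring of \cite{GS}, with its lattice enlarged from the adjoint group to $G$.

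\begin{theorem*}[Thm.~\ref{thm:trace}]
There is an algebra homomorphism
\[
\Tr:\cS(\Sigma)\to\LL(\Sigma)
\]
which is independent of the triangulation and equivariant for the mapping class group. At $q=1$ it expands functions on local systems in cluster coordinates.
\end{theorem*}

Our main result determines the image. Let $Z$ be the representation ring of $T^n$. Loops around the punctures map its subring of Weyl group invariants $Z^W$ to the centre of the skein algebra.

\begin{theorem*}[Thm.~\ref{thm:main}]
The quantum trace is injective on $\A(\Sigma)$ and induces an isomorphism
\[
\A(\Sigma)[\partial^{-1}]\otimes_{Z^W}Z\;\cong\;\LL(\Sigma),
\]
where $[\partial^{-1}]$ denotes localisation at the boundary arcs labelled by $V_\rho$.
\end{theorem*}

By \cite{BGJV}, this localisation inserts a Weyl defect along each boundary arc. For surfaces without boundary we obtain a description of the ordinary skein algebra.

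\begin{corollary*}[Cor.~\ref{cor:invariants}]
Let $\Sigma$ be a punctured surface of negative Euler characteristic without boundary. Then
\[
\SkAlg_G(\Sigma)\cong\LL(\Sigma)^{W^n}
\qquad\text{and}\qquad
\SkAlg_{G_\ad}(\Sigma)\cong O_q(\mathcal X_{G_\ad,\Sigma})^{W^n}.
\]
\end{corollary*}

The last ring is the cluster quantisation of the character variety defined in \cite{GS}. All our results concern generic $q$ and universal Laurent rings. We make no claims about roots of unity or about generation by cluster variables.

\paragraph{Quantum traces and cluster structures}
The quantum trace for $\SL_2$ is due to Bonahon and Wong \cite{BW}. It was extended to $\SL_3$ by Kim \cite{Kim} and to $\SL_n$ by L\^e and Yu \cite{LY}. For unpunctured surfaces, skein and cluster algebras have been compared for $\SL_2$ by Muller \cite{Muller}, for $\mathfrak{sl}_3$ and $\mathfrak{sp}_4$ by Ishibashi and Yuasa \cite{IY}, and for $\SL_n$ by Cao, Huang and Wang \cite{HW,CHW}. In general type, Ishibashi and Oya \cite{IO26} study the quantum configuration spaces of decorated flags, which correspond to polygons. Shen \cite{ShenQG} identifies the quantum group with Weyl group invariants on the punctured digon in simply-laced type.

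We follow these works in cutting the surface into triangles and killing the ``bad arcs'' of \cite{CL}. We also use the cluster realisation of quantum Borel subalgebras by potentials \cite{SS,Ip,GS}, and the idea of controlling a function by its highest and lowest terms, which comes from \cite{FG06a}. The main external inputs are the classical cluster atlas of \cite{GS} and Shen's computation of its ring of functions \cite{Shen}. They are stated in Theorem~\ref{thm:GS}.

\paragraph{The method}
There are two obstacles. First, a flip in general type is a long sequence of mutations, and we cannot follow a skein through it. We avoid this by observing that the skein algebra of a polygon is generated by its corner arcs. Their images are built from elements which are monomials in some chart, and such elements are determined by their classical limits.

Second, the algebras are infinite-dimensional, so an isomorphism at $q=1$ need not be one at generic $q$. We construct a basis of skeins in which every universally Laurent element has a possibly infinite expansion. We then use the classical limit to prove that the expansion terminates.

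\subsection{Organisation of the paper}

Section~\ref{sec:skein} sets up the cutting of skein algebras and the calculus of corner arcs. Section~\ref{sec:cluster} recalls the cluster atlas and lifts its potentials. Section~\ref{sec:trace} constructs the quantum trace and ends with the statement of the isomorphism theorem. Section~\ref{sec:proof} contains its proof.

\section{Skein algebras with gates}\label{sec:skein}

Throughout, $G$ is a simply connected simple complex group, with Borel subgroup $B=NT$, Weyl group $W$, and weight and root lattices $P\supset Q$. We write $\mu^*=-w_0\mu$ and $\alpha_{i^*}=\alpha_i^*$. Let $\bar w_0\in G$ be the lift of $w_0$ built from $\bar s_i=e^{-E_i}e^{F_i}e^{-E_i}$.

Let $\K=\CC(q^{1/d})$, where $d$ is sufficiently divisible and depends only on $G$. Unless stated otherwise we work over the local ring $\bA\subset\K$ at $\hbar=q^{1/d}-1$, so our theorems also hold over $\K$. A submodule $M$ of a free module is \emph{\bf saturated} if $\hbar x\in M$ implies $x\in M$. A map of free modules which is injective modulo $\hbar$ is injective and has saturated image.

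The category $\Rep_qG$ consists of the finite sums of Weyl modules $V_\lambda$ over $\bA$. Its braiding is $\sigma=\flip\circ R$, where $R$ lies in a completion of $U_q(\mathfrak b)\otimes U_q(\mathfrak b_-)$ and has Cartan part $q^{(\wt,\wt)}$.

\subsection{The half twist and cutting}

We use the \emph{\bf half twist} $Y$ of \cite{ST}. It is an invertible element of the completion of $U_q(\mathfrak g)$, fixed by diagram automorphisms, such that
\begin{equation}\label{eq:halftwist}
\Delta(Y)=(Y\otimes Y)R=R_{21}(Y\otimes Y).
\end{equation}
It takes weight $\mu$ to weight $w_0\mu$, and conjugation by it exchanges $E_i$ with $-F_{i^*}$. It exchanges highest and lowest vectors, normalised by divided powers, up to a factor $\pm q^a$. After multiplying by a central sign, we may assume that its classical limit is $\bar w_0$.

We take $Y^2$ as the twist of $\Rep_qG$. For $\SL_2$ this gives the Kauffman bracket. It differs from the standard twist by the sign $\bar w_0^2$, which is trivial on $\Rep_qG_\ad$ and in general can be removed by choosing a spin structure.

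\begin{definition}
A \emph{\bf marked surface} $\Sigma$ is a compact oriented surface with a finite set of \emph{\bf vertices}, including at least one on each boundary component. Interior vertices are \emph{\bf punctures}, and the boundary intervals between vertices are \emph{\bf gates}. By a triangulation we mean an ideal triangulation without self-folded triangles, and we assume that $\Sigma$ has one.
\end{definition}

Our surfaces are connected, except when they arise from cutting.

\begin{definition}
The algebra $\cS(\Sigma)$ is spanned by pairs $[\Gamma;\xi]$. Here $\Gamma$ is a $\Rep_qG$-coloured ribbon graph in the thickened complement of the vertices, ending on the gates. Reading its ends on a gate $e$ from left to right, facing outwards, gives an object $V_e$. The \emph{\bf state} $\xi$ is a linear form on $\bigotimes_eV_e$.

We impose the skein relations, and the coend relations which absorb a coupon next to a gate into the state. In a product $xy$, the graph of $x$ lies above that of $y$ and enters each gate to its left, and the states are tensored.

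A state is \emph{\bf highest} at $e$ if it vanishes on every $F_iV_e$. The subalgebra $\A(\Sigma)$ is spanned by the skeins whose state is highest at every gate.
\end{definition}

Thus $\cS(\Sigma)$ is the internal skein algebra with $G$-gates. Passing to highest states is the same as attaching a copy of $O_q(G/N)$ at each gate and taking invariants, so $\A(\Sigma)$ is the internal skein algebra with $T$-gates of \cite{JLSS,BGJV}. Each gate $e$ gives a $P$-grading $\wt_e$, which records the weight space of $V_e$ supporting the state.

Define a bilinear form on $V^*\otimes V$ by $\beta_V(f,u)=f(Y^{-1}u)$.

\begin{lemma}\label{lem:cut}
Let $\Sigma'$ be obtained by cutting $\Sigma$ along an ideal arc. Fuse the strands crossing the arc into one strand of colour $V$, cut it, and give the two new ends the state $\beta_V$. This defines an algebra homomorphism $\cS(\Sigma)\to\cS(\Sigma')$, independent of the direction chosen for the strand. Cuts along disjoint arcs commute.
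\end{lemma}

\begin{proof}
The map is well defined because $Y$ commutes with morphisms. View the original skein as the cut skein capped off by $\ev_V$.

Consider two skeins crossing the arc with colours $V$ and $U$. The product of their cuts has the objects $V^*\otimes U^*$ and $V\otimes U$ at the new gates. Their product in $\Sigma$ is recovered by applying $\sigma_{V,U}$ and then $\ev_{U\otimes V}$. Multiplicativity is therefore the identity
\[
Y^{-1}_{U\otimes V}\circ\sigma_{V,U}=\flip\circ(Y^{-1}\otimes Y^{-1}),
\]
which follows from \eqref{eq:halftwist}.

Reversing the strand replaces $\beta_V(f,u)$ by $f(S(Y)^{-1}\kappa u)$, where $\kappa=\mathsf uY^2$ is the pivotal element and $\mathsf u$ is Drinfeld's element. Apply the antipode to the first leg of $\Delta(Y)=R_{21}(Y\otimes Y)$ and multiply. This gives $S(Y)\mathsf uY=1$. Since $S(Y^2)=Y^2$, we get $\kappa=S(Y)^{-1}Y=S(Y)Y^{-1}$, so the form is unchanged. The last claim holds because the construction is local.
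\end{proof}

The form $\beta_V$ pairs weight $\mu^*$ with weight $\mu$. So the image is \emph{\bf balanced}: its weights at the two new gates are exchanged by $*$.

\subsection{Corner arcs}

Let $v$ be a boundary vertex, with distinct gates $e$ on its left and $e'$ on its right. The arc around $v$ is $\coev_V$, with an end $V$ at $e$ and an end $V^*$ at $e'$. Define the \emph{\bf corner matrix} $g_v$, with entries in $\cS(\Sigma)$, by
\begin{equation}
\langle\xi,g_vu\rangle=[\coev_V;\ \xi\otimes\beta_V(-,u)],\qquad \xi\in V^*,\ u\in V.
\end{equation}
An entry with row weight $\nu$ and column weight $\mu$ has $\wt_e=\nu$ and $\wt_{e'}=\mu^*$.

The product of two such arcs is the arc of colour $V\otimes U$ with one crossing at $e'$. The identity $\Delta(Y^{-1})=R^{-1}(Y^{-1}\otimes Y^{-1})$ absorbs this crossing into the state. Hence $g_v$ defines an algebra map $O_q(G)\to\cS(\Sigma)$, whose image we call $O_v$. If the corner is cut into corners $c_1,\dots,c_m$ of distinct triangles, then by construction
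\begin{equation}\label{eq:cutcorner}
g_v\mapsto g_{c_1}\cdots g_{c_m}.
\end{equation}

Recall that if disjoint arcs between gates form a spine of $\Sigma$, then ordered multiplication identifies $\cS(\Sigma)$ with a tensor product of copies of $O_q(G)$, one for each arc \cite{BBJ,Cooke}. In particular, the corner arcs generate $\cS(\Sigma)$ for a polygon or a once-punctured polygon.

Let $I\subset O_q(G)$ be the annihilator of $U_q(\mathfrak b)$, so that $O_q(B)=O_q(G)/I$. Write $I_v\subset O_v$ for its image. Define $k^\mu,n_i\in O_q(B)$ by
\[
g\,u=k^\mu u+\sum_in_ik^\mu E_iu+(\text{terms of higher weight}),\qquad u\text{ of weight }\mu.
\]
These elements generate $O_q(B)$ over $\K$, and
\begin{equation}\label{eq:coproduct}
\Delta(k^\mu)=k^\mu\otimes k^\mu,\qquad \Delta(n_i)=n_i\otimes1+k^{\alpha_i}\otimes n_i.
\end{equation}

\begin{lemma}\label{lem:bad}
We have $I_v\cS(\Sigma)=\cS(\Sigma)I_v$. Modulo this ideal, every homogeneous element $y$ satisfies
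\begin{equation}\label{eq:kcomm}
k_v^\mu\,y=q^{(\mu^*,\wt_{e'}y)-(\mu,\wt_ey)}\,y\,k_v^\mu.
\end{equation}
\end{lemma}

\begin{proof}
We begin with an observation which we use again later.
\begin{quote}
$(\dagger)$ Composing the state of a corner arc with $U_q(\mathfrak b)$ at its end $V$, or with $U_q(\mathfrak b_-)$ at its end $V^*$, multiplies $g_v$ on the left, or on the right, by an element of $U_q(\mathfrak b)$.
\end{quote}
The first case is clear. The second follows from $\beta_V(af,u)=\beta_V(f,YS(a)Y^{-1}u)$.

For $x\in O_v$, let $x\sqcup y$ be the skein in which the corner arc is small and disjoint from $y$. To obtain $xy$ from it, we move the end $V$ over the ends of $y$ at $e$. This composes the state with $R^{-1}$, whose first leg acts on the corner arc. To obtain $yx$, we move the end $V^*$ under the ends of $y$ at $e'$. This composes the state with $R^{-1}$, whose second leg acts on the corner arc.

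The ideal $I$ is stable under left and right translation by $U_q(\mathfrak b)$. By $(\dagger)$, both $I_v\cS$ and $\cS I_v$ therefore equal the span of $I_v\sqcup\cS$. When $x=k_v^\mu$, only the Cartan part of $R^{-1}$ survives modulo this span. Thus $xy=q^{-(\mu,\wt_ey)}\,x\sqcup y$ and $yx=q^{-(\mu^*,\wt_{e'}y)}\,x\sqcup y$.
\end{proof}

For a triangle $t$ we number the corners $0,1,2$, so that corner $c$ runs from the gate $e_c$ to the gate $e_{c+1}$. Multiplication identifies $O_1\otimes O_2$ with $\cS(t)$.

\begin{lemma}\label{lem:cyclic}
In $\cS(t)$ we have $\beta_V(g_0f,u)=\beta_V(f,g_1Yg_2u)$ for all $f\in V^*$ and $u\in V$.
\end{lemma}

\begin{proof}
Let $u_a,u^a$ be dual bases of $V$ and $V^*$. An entry of $g_1Yg_2$ has the state $\sum_a\beta_V(-,Yu_a)\otimes u^a=\ev_V$ at $e_2$. This is a morphism, so it joins the two arcs into a single arc from $e_1$ to $e_0$. Reversing that arc gives the arc of colour $V^*$ around corner $0$. The states agree because $\beta$ is invariant under reversal.
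\end{proof}

Finally, fix a reduced word $(i_1,\dots,i_\ell)$ for $w_0$. The iterated coproduct, followed by restriction to rank one, gives the \emph{\bf Feigin homomorphism} \cite{Ber}
\[
k^\mu\mapsto K^\mu,\qquad n_i\mapsto\sum_{j:\,i_j=i}y_j
\]
from $O_q(B)$ to the quantum torus with relations
\begin{equation}\label{eq:feigin}
K^\mu K^\nu=K^{\mu+\nu},\qquad K^\mu y_j=q^{-(\mu,\alpha_{i_j})}y_jK^\mu,\qquad y_jy_l=q^{(\alpha_{i_j},\alpha_{i_l})}y_ly_j\quad(j<l).
\end{equation}
Its values are polynomial in the $y_j$. At $q=1$ it is pullback along $x_{i_1}(y_1)\cdots x_{i_\ell}(y_\ell)h$, where $x_i(y)=e^{yE_i}$ and $h\in T$, so it is injective modulo $\hbar$.

Write $\Delta_{\gamma,\delta}$ for the matrix coefficient whose row and column are the extremal vectors of weights $\gamma$ and $\delta$. Each of the following is sent to a monomial times a power of $q$:
\begin{equation}\label{eq:minors}
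\Delta_\lambda:=\Delta_{\lambda^*,-\lambda},\qquad
\Delta_{\varpi_i^*-\alpha_i^*,\,-\varpi_i}\ \text{ if }i_1=i^*,\qquad
\Delta_{\varpi_i^*,\,\alpha_i-\varpi_i}\ \text{ if }i_\ell=i.
\end{equation}
Indeed, by the weights of Demazure modules, the only product $E_{i_1}^{(m_1)}\cdots E_{i_\ell}^{(m_\ell)}$ which contributes is the one passing through extremal vectors. Every $y_j$ occurs in the image of $\Delta_\rho$.

\section{Quantum cluster charts}\label{sec:cluster}

\subsection{Background on universal Laurent rings}

A chart of a cluster Poisson variety has a lattice $\Lambda$ with a skew form, and a basis divided into mutable and frozen vectors. Its quantum torus has basis $X^\xi$, with $X^\xi X^\eta=q^{\langle\xi,\eta\rangle}X^{\xi+\eta}$. A \emph{\bf monomial} will mean one of the $X^\xi$. We allow exponents $\xi\in\frac1D\Lambda$, where $D=|P/Q|$.

A mutation is conjugation by the quantum dilogarithm series in a mutable variable, followed by a change of basis \cite{FG09}. It is defined and invertible over $\bA$. Let $\widehat\LL$ be the ring of elements which remain finite sums under every sequence of mutations. It is saturated in each quantum torus and graded by $\frac1D\Lambda/\Lambda$, and its part of degree zero is the usual universal Laurent ring. We write $\widehat\LL^\cl$ for the same construction at $q=1$, so that $\widehat\LL/\hbar\subset\widehat\LL^\cl$.

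We use three standard facts. They reduce to quantum cluster algebras with principal coefficients, where the fractional exponents affect only frozen variables.

\begin{description}
\item[(Q1)] An element of one quantum torus lies in $\widehat\LL$ if it remains a finite sum under each single mutation \cite{BZ05}.
\item[(Q2)] Relations between classical cluster transformations hold for the quantum ones \cite{FG09,KN}. Hence symmetries of the classical atlas act on $\widehat\LL$.
\item[(Q3)] If a classical universally Laurent function is a monomial in some chart, then the corresponding quantum monomial lies in $\widehat\LL$ and does not depend on that chart. We call it the \emph{\bf canonical lift}.
\end{description}

Canonical lifts are used in the same way in \cite{GS}. To see (Q3), note that for a monomial the test in (Q1) does not involve $q$. A monomial passing it is a quantum cluster monomial. In any other chart, its expansion lies between a lowest and a highest term, both with coefficient one \cite{Tran,GHKK}. If its classical limit in that chart is a monomial, these two terms coincide.

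\subsection{The Goncharov--Shen atlas}

Let $\cP_\Sigma$ be the moduli stack of $G_\ad$-local systems on $\Sigma$ with a flat flag near each vertex and a pinning on each gate. A pinning is a frame in which the two adjacent flags are the standard opposite pair. Without boundary, $\cP_\Sigma$ is the Fock--Goncharov space $\mathcal X_{G_\ad,\Sigma}$.

Parallel transport around a boundary vertex $v$, from pinning to pinning, gives an element $b_v$ of the Borel subgroup. We put $K_v^\mu=k^\mu(b_v)$ for $\mu\in Q$, and $\sW_{v,i}=n_i(b_v)$. For a triangle,
\[
\cP_t=\{(b_0,b_1,b_2)\mid b_0\bar w_0b_1\bar w_0b_2\bar w_0=1\}.
\]
When triangles are glued, the elements $b_c$ at adjacent corners multiply. Rescaling the pinning on a gate $e$ gives a grading $\wt_e$, which we normalise as for corner matrices.

\begin{theorem}[{\cite{GS,Shen}; see also \cite{FG06b,IO23}}]\label{thm:GS}
The stack $\cP_\Sigma$ has a cluster Poisson atlas with the following properties.
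\begin{enumerate}
\item A corner $c$ of a triangle and a reduced word for $w_0$ determine a chart. Write $b_c=x_{i_1}(y_1)\cdots x_{i_\ell}(y_\ell)h$, and let $j_1<\dots<j_m$ be the positions of the letter $i$. The coordinates are, for each $i$,
\[
y_{j_1},\quad y_{j_2}/y_{j_1},\quad\dots,\quad y_{j_m}/y_{j_{m-1}},\quad K_c^{\alpha_i}/y_{j_m},
\]
together with frozen coordinates on the side opposite to $c$. Each such row is a linear subquiver whose two ends are frozen. Mutation at $X$ multiplies its predecessor in the row by $1+X$.
\item The frozen coordinates on a side $e$ have the simple roots as their weights $\wt_e$, and all other coordinates have $\wt_e=0$. The map $b_c$ is Poisson for the standard Poisson--Lie structure.
\item A triangulation with such a chart in each triangle gives a chart of $\cP_\Sigma$ by amalgamation. Its lattice is the balanced part of $\bigoplus_t\Lambda_t$, and the products of matching frozen coordinates on interior edges become mutable.
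\item All these charts are related by mutations. Changing the chart in a triangle, or flipping the diagonal of a quadrilateral, uses the mutations of that polygon. Diagram automorphisms of $G$ permute the charts.
\item On a once-punctured polygon, the action of $W$ which changes the flag at the puncture is by cluster transformations. If $\Sigma$ has at least two vertices, this induces an action of $W^n$ on $\widehat\LL$. The factor at a puncture $p$ acts inside the polygon formed by the triangles at $p$, in a triangulation with no edge from $p$ to itself.
\item The classical universal Laurent ring, with integer exponents, is the ring of regular functions on $\cP_\Sigma$.
\end{enumerate}
\end{theorem}

By part 2 we may normalise the quantum parameter so that the monomials $y_j$ and $K_c^\mu$ satisfy \eqref{eq:feigin}.

By part 6, $K_c^\mu$ is a unit of the classical universal Laurent ring. Any such unit is a multiple of a monomial in every chart, and its exponent pairs to zero with the mutable vectors. Taking roots therefore gives monomials $K_c^\mu\in\widehat\LL(t)$ for all $\mu\in P$.

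\begin{definition}\label{def:L}
Let $\Xi_t$ be the lattice generated by $\Lambda_t$ and the exponents of all the $K_c^\mu$ with $\mu\in P$. The \emph{\bf quantum universal Laurent ring} $\LL(\Sigma)\subset\widehat\LL(\Sigma)$ consists of the elements whose exponents lie in $\bigoplus_t\Xi_t$.
\end{definition}

This definition uses a triangulation. Theorems~\ref{thm:trace} and \ref{thm:main} will show that the subring does not depend on it.

\subsection{Lifting the potentials}

\begin{lemma}\label{lem:Kcomm}
In the quantum torus of a triangle, each $K_c^\mu$ satisfies the relation \eqref{eq:kcomm}.
\end{lemma}

\begin{proof}
We may assume $\mu\in Q$. The monomial $K_c^\mu$ commutes with the mutable variables. Glue a second triangle to the side opposite to $c$. Then $K_c^\mu$ is still a unit, so it commutes with the new mutable variables, and hence with the frozen variables of that side.

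It follows that the power of $q$ by which $K_c^\mu$ commutes with $y$ is a linear function of $(\wt_ey,\wt_{e'}y)$, and this function does not depend on the chart. In a chart based at $c$, the elements $y_j$ and $K_c^\nu$ have weights $(\alpha_{i_j},0)$ and $(\nu,\nu^*)$. These span, and on them \eqref{eq:feigin} agrees with \eqref{eq:kcomm}.
\end{proof}

\begin{lemma}\label{lem:potential}
Let $v$ be a boundary vertex whose corners $c_1,\dots,c_m$ lie in distinct triangles. Then $\sW_{v,i}$ has a canonical lift. Denoting the lifts by the same letters, we have
\begin{equation}\label{eq:potential}
\sW_{v,i}=\sum_{r=1}^mK_{c_1}^{\alpha_i}\cdots K_{c_{r-1}}^{\alpha_i}\sW_{c_r,i},
\qquad\text{and}\qquad
\sW_{c,i}=\sum_{j:\,i_j=i}y_j\ \text{ in a chart based at }c.
\end{equation}
\end{lemma}

\begin{proof}
Base the charts at $c_1,\dots,c_m$ and substitute the second formula into the first. The result is a sum of monomials $X^{\xi_1}+\dots+X^{\xi_s}$ with classical limit $\sW_{v,i}$. The rows of the letter $i$ amalgamate to a single row, whose mutable vectors are the differences $\xi_{r+1}-\xi_r$.

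By \eqref{eq:feigin}, $\langle\xi_r,\xi_{r'}\rangle=(\alpha_i,\alpha_i)/2$ whenever $r<r'$. Mutation at $\xi_s-\xi_{s-1}$ therefore fixes the first $s-2$ terms, and by Theorem~\ref{thm:GS}(1) it turns the last two into one monomial. We obtain a shorter sum of the same form. After $s-1$ mutations the sum is a monomial. Its classical limit is a regular function, so it is the canonical lift.
\end{proof}

\section{The quantum trace}\label{sec:trace}

\subsection{The triangle}

Let $a$ be a rational coweight with $a^*=a$. Then $q^aY$ again satisfies \eqref{eq:halftwist} and has the same square as $Y$. We may therefore use it in place of $Y$ to define cutting and corner matrices. This does not change the algebra $\cS(\Sigma)$, and it replaces $g_v$ by $g_vq^{-a}$.

\begin{proposition}\label{prop:triangle}
After one such renormalisation of $Y$, there is a unique algebra homomorphism $\Phi:\cS(t)\to\LL(t)$ which, at each corner $c$, kills $I_c$ and satisfies
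\[
\Phi(k_c^\mu)=K_c^\mu,\qquad\Phi(n_{c,i})=\sW_{c,i}.
\]
\end{proposition}

\begin{proof}
Uniqueness holds because the corners generate. We work over $\K$ until the last step, and write $\doteq$ for equality up to a sign and a power of $q$.

\medskip\noindent\textbf{Step 1: Reduce at two corners.}
Let $\cH$ be the quotient of $\cS(t)=O_1\otimes O_2$ by the ideal generated by $I_1$ and $I_2$. By Lemma~\ref{lem:bad} it is $O_q(B)\otimes O_q(B)$ as a module. Evaluating Lemma~\ref{lem:cyclic} on extremal vectors gives the following identities in $\cH$, with the minors taken at corner $0$:
\begin{equation}\label{eq:gauss}
\Delta_\lambda\doteq k_1^{w_0\lambda}k_2^\lambda,\qquad
\Delta_{\varpi_i^*-\alpha_i^*,\,-\varpi_i}\doteq k_1^{w_0\varpi_i}\,n_{2,i}\,k_2^{\varpi_i-\alpha_i},\qquad
\Delta_{\varpi_i^*,\,\alpha_i-\varpi_i}\doteq n_{1,i^*}\,k_1^{w_0\varpi_i}k_2^{\varpi_i}.
\end{equation}

Let $\cH'$ be the algebra obtained from $O_q(G)$, placed at corner $0$, by adjoining elements $k_1^\mu$ subject to \eqref{eq:kcomm}. The map $\cH'\to\cH$ is defined over $\bA$. Modulo $\hbar$ it is pullback along a map $B\times B\to G\times T$, which is dominant by the Bruhat decomposition. Hence it is injective.

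By \eqref{eq:gauss} and \eqref{eq:kcomm}, the $\Delta_\lambda$ are invertible in $\cH$ and $q$-commute with homogeneous elements. By \eqref{eq:gauss} again, $\cH'[\Delta_\rho^{-1}]$ contains the generators at corners $1$ and $2$. Therefore $\cH=\cH'[\Delta_\rho^{-1}]$.

\medskip\noindent\textbf{Step 2: Construct the map up to scalars.}
Fix a chart based at corner $0$. By Lemma~\ref{lem:Kcomm}, the Feigin homomorphism extends to $\cH'$ by $k_1^\mu\mapsto K_1^\mu$. It sends $\Delta_\rho$ to a unit, so it extends to a homomorphism $\Phi_0$ on $\cH$. By Lemma~\ref{lem:potential}, $\Phi_0$ kills $I_0$ and sends $k_0^\mu$, $n_{0,i}$ and $k_1^\mu$ to canonical lifts. So the maps obtained from different reduced words agree under mutation.

At $q=1$, Lemma~\ref{lem:cyclic} reads
\begin{equation}\label{eq:classicalcyclic}
g_0^{-1}\bar w_0^{-1}=\bar w_0^{-1}g_1\bar w_0g_2,
\end{equation}
which in $G_\ad$ is the equation of $\cP_t$. By \eqref{eq:minors} and \eqref{eq:gauss}, $\Phi_0$ sends each of $k_2^\mu$, $n_{1,i}$ and $n_{2,i}$ to a monomial in a suitable chart, up to a sign and a power of $q$. By \eqref{eq:classicalcyclic} and (Q3), these monomials are $K_2^\mu$, $\sW_{1,i}$ and $\sW_{2,i}$.

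The signs are positive. For the $\sW_{c,i}$ this is because they are subtraction-free in every chart. For $k_2^\lambda$, take the highest diagonal entry of \eqref{eq:classicalcyclic} in $V_\lambda$, with all the $y_j$ positive. On the left, $g_0^{-1}$ and $\bar w_0^{-1}$ each contribute $(-1)^{\langle\lambda,2\rho^\vee\rangle}$, and these cancel.

\medskip\noindent\textbf{Step 3: Remove the scalars.}
A \emph{rescaling} is an automorphism of $\cS(t)$ which multiplies a homogeneous element by $q^{\sum_e\langle\zeta_e,\wt_e\rangle}$, for rational coweights $\zeta_e$. Call a homomorphism \emph{normalised} if it kills every $I_c$, sends $n_{c,i}$ to $\sW_{c,i}$, and sends $k_c^\mu$ to $q^{\langle a_c,\mu\rangle}K_c^\mu$ for some rational coweights $a_c$. The element $n_{c,i}$ has weight $\alpha_i$ at $e_c$ and weight zero at the other gates. So a rescaling turns $\Phi_0$ into a normalised homomorphism $\Phi$.

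There is only one normalised homomorphism. Indeed, given two, a rescaling at $e_1$ and $e_2$ makes them agree on $k_0^\mu$ and $k_1^\mu$. They then agree on $\cH'$, hence on $\cH$. Evaluating on $n_{1,i}$ and $n_{2,i}$ shows that the rescaling was trivial.

Rotation of the triangle and the diagram automorphism $*$ act on both $\cS(t)$ and $\LL(t)$, and they permute our generators. By uniqueness they commute with $\Phi$. Hence $a_0=a_1=a_2=a$ with $a^*=a$. Replacing $Y$ by $q^aY$ fixes each $n_{c,i}$ and multiplies $k_c^\mu$ by $q^{-\langle a,\mu\rangle}$, which gives the required formulas.

Finally, $\Phi$ restricts on each $O_c$ to the Feigin homomorphism in a chart based at $c$. It is therefore defined over $\bA$ and takes values in $\LL(t)$.
\end{proof}

We fix this normalisation of $Y$ from now on.

In a chart based at corner $0$, the monomials $y_j$, $K_0^{\alpha_i}$ and $K_1^{\alpha_i}$ are birational coordinates on $\cP_t$, so their exponents are a basis of $\Lambda_t$. By \eqref{eq:gauss}, the exponents of $y_j$, $K_0^{\varpi_i}$ and $K_1^{\varpi_i}$ are then a basis of $\Xi_t$. Reading off weights, we find
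\begin{equation}\label{eq:lattice}
\Lambda_t=\{\xi\in\Xi_t\mid\wt_e\xi\in Q\text{ for all three sides }e\}.
\end{equation}

\subsection{General surfaces}

\begin{definition}
The \emph{\bf quantum trace} $\Tr$ of a triangulated surface is the homomorphism which cuts along every interior edge and then applies $\Phi$ in each triangle.
\end{definition}

Its image is balanced, so it lies in the quantum torus of the amalgamated chart.

\begin{theorem}\label{thm:trace}
The quantum trace takes values in $\LL(\Sigma)$. As a map to $\widehat\LL(\Sigma)$ it is independent of the triangulation, and hence equivariant for the mapping class group. If $\Sigma$ has at least two vertices, its image is fixed by $W^n$.
\end{theorem}

\begin{proof}
First let $\Sigma$ be a quadrilateral, or a once-punctured polygon triangulated by spokes, and let $v$ be a boundary vertex. By \eqref{eq:cutcorner}, $\Tr$ kills $I_v$. Comparing \eqref{eq:coproduct} with \eqref{eq:potential}, we see that it sends $k_v^\mu$ and $n_{v,i}$ to the canonical lifts of $K_v^\mu$ and $\sW_{v,i}$.

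The corners generate $\cS(\Sigma)$, so the image lies in $\widehat\LL(\Sigma)$. The classical functions $K_v^\mu$ and $\sW_{v,i}$ depend neither on the diagonal of the quadrilateral nor on the flag at the puncture. By (Q3), the same is true of their lifts. So the two traces of the quadrilateral agree, and the trace of the punctured polygon is $W$-invariant.

Now let $\Sigma$ be arbitrary. Cuts commute, so $\Tr$ factors through the trace of any such polygon formed by triangles of the triangulation. Each mutable variable of the chart is a mutable variable of a triangle or of a quadrilateral. Thus the image passes the test (Q1).

Any two triangulations are related by flips which avoid self-folded triangles \cite{LF}. The remaining claims now follow from parts 4 and 5 of Theorem~\ref{thm:GS}.
\end{proof}

\subsection{Peripheral skeins and the isomorphism theorem}

For any vertex $v$ and any $\mu\in P$, let $z_v^\mu$ be the monomial proportional to $\prod_cK_c^\mu$, where $c$ runs over the corners at $v$. It is balanced. When we commute it past a balanced element, the contributions of the interior edges to \eqref{eq:kcomm} cancel in pairs. So $z_v^\mu$ commutes with all mutable variables and is a unit of $\LL(\Sigma)$. It is central if $v$ is a puncture.

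Let $Z=\bA[P^n]$, with one factor for each puncture, and let $Z^W$ be its ring of $W^n$-invariants. The monomials $z_p^\mu$ define a map $Z\to\LL(\Sigma)$. The loops $\gamma_{p,V}$ of colour $V$ around the punctures define a map from $Z^W$ to the centre of $\A(\Sigma)$. For a boundary vertex $v$, let $a_v^\lambda\in\A(\Sigma)$ be the arc around $v$ of colour $V_\lambda$, with highest states. We call it a \emph{\bf boundary arc}.

\begin{lemma}\label{lem:peripheral}
We have $\Tr(\gamma_{p,V})=\sum_\mu\dim V[\mu]\,z_p^\mu$, where $V[\mu]$ is the weight space. Moreover, $\Tr(a_v^\lambda)$ is $z_v^\lambda$ times a unit of $\bA$.
\end{lemma}

\begin{proof}
Cutting the loop produces disjoint corner arcs, one for each corner at $p$. A side which meets two of them carries the object $V^*\otimes V$. On this object $Y^{-1}=(Y^{-1}\otimes Y^{-1})R_{21}^{-1}$. So cutting the two strands together differs from cutting them separately by an $R$-matrix of the kind described in $(\dagger)$. As in the proof of Lemma~\ref{lem:bad}, rewriting the disjoint arcs in a triangle as a product inserts further $R$-matrices of this kind.

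Thus $\Tr(\gamma_{p,V})$ is a sum of traces of products of upper triangular corner matrices and elements of $U_q(\mathfrak b)$, with the entries multiplied in some order. Only the weight-preserving terms contribute to a trace. They give
\[
\Tr(\gamma_{p,V})=\sum_\mu\dim V[\mu]\,q^{\psi(\mu)}z_p^\mu,
\]
where $\psi$ is a quadratic form, independent of $V$, which comes from the Cartan parts of the $R$-matrices. Since $\gamma_{p,V\otimes U}=\gamma_{p,V}\gamma_{p,U}$, comparing highest terms shows that $\psi$ is additive on dominant weights. Hence $\psi=0$.

For a boundary arc we take the highest diagonal entry of such a product in place of its trace. Again only the weight-preserving term contributes.
\end{proof}

We can now state our main result.

\begin{theorem}\label{thm:main}
The quantum trace is injective on $\A(\Sigma)$. The boundary arcs $a_v^\rho$ generate an Ore set $\partial$, and $\Tr$ extends to an isomorphism of algebras
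\[
\E:=\A(\Sigma)[\partial^{-1}]\otimes_{Z^W}Z\xrightarrow{\ \cong\ }\LL(\Sigma).
\]
\end{theorem}

\section{Proof of the isomorphism theorem}\label{sec:proof}

We fix a triangulation and write $\A=\A(\Sigma)$ and $\LL=\LL(\Sigma)$. We first treat the triangle, then construct a basis of $\E$, then prove the theorem at $q=1$. The last step lifts this to generic $q$.

\subsection{The triangle}

Let $\widetilde\cP_t$ be the variety of solutions of \eqref{eq:classicalcyclic} in $B^3$. It is the open subset $\Delta_\rho\neq0$ of $B\times T$, with coordinates $(b_0,K_1)$, and it is a finite cover of $\cP_t$. It parametrises triples of pairwise opposite flags with an adapted frame on each side.

An adapted frame is the same as a lift to $G/N$ of either one of its two flags. Highest states at $e_c$ read off the lift of the flag at corner $c-1$, while lowest states read off the lift of the flag at corner $c$. Each choice identifies $\widetilde\cP_t$ with the locus of pairwise opposite flags in $(G/N)^3/G$. In particular, $\Phi$ is injective on
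\[
\A(t)/\hbar=\CC[(G/N)^3]^G.
\]
This ring is factorial. The $K_c^{\varpi_i}$ are the pairings between consecutive flags, and their weights show that they are distinct primes.

For the side $e=e_2$, let $\B_e\subset\LL(t)$ be the subalgebra generated by $\Phi(O_0)$ and the $K_1^\mu$. We define $\B_e$ for the other sides by rotation. It is saturated, and $\B_e/\hbar=\CC[B\times T]$.

\begin{lemma}\label{lem:triangleiso}
For $e=e_2$ we have
\[
\LL(t)=\B_e[K_2^{-\rho}]=\Phi(\A(t))[K_0^{-\rho},K_1^{-\rho},K_2^{-\rho}].
\]
Moreover, $\Phi$ sends every skein whose state is highest at $e$ into $\B_e$.
\end{lemma}

\begin{proof}
For each $i$, choose a chart based at corner $0$ whose word ends in $i$. Let $M\subset\LL(t)$ consist of the elements which involve no negative power of $y_\ell$ in any of these charts. Then $M$ is saturated and graded, and it contains $\B_e$. Since $y_\ell$ occurs in $K_2^\rho$, we have $\LL(t)=M[K_2^{-\rho}]$.

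Take $f\in M/\hbar$ homogeneous. By Theorem~\ref{thm:GS}(6) a power of $f$ is regular on $\widetilde\cP_t$, so $f$ is regular there. The complement of $\widetilde\cP_t$ in $B\times T$ has one irreducible component for each $i$, on which $b_0$ generically lies in $B_-w_0s_iB_-$. This component is dominated by the locus $y_\ell=0$ of our $i$th chart. So $f$ is regular on $B\times T$.

Thus $M=\B_e+\hbar M$. Each weight space of $\B_e$ is saturated of finite rank, hence a direct summand of the quantum torus. It follows that $M=\B_e$. This proves the first equality and shows that $\Phi$ is surjective.

For the second equality, let $x$ be a skein with object $V$ at the gate $e_c$. Let $v_\lambda\in V_\lambda$ be a highest vector. The skein $x\cdot\langle\eta,g_cv_\lambda\rangle$ has the object $V\otimes V_\lambda$ at $e_c$, and its image is $\eta(v_\lambda)\Phi(x)K_c^\lambda$. By linearity, if we give this graph any state on $V\otimes V_\lambda$, its image depends only on the restriction of that state to $V\otimes v_\lambda$.

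For $\lambda$ large, $V\otimes v_\lambda$ maps isomorphically onto $(V\otimes V_\lambda)/\sum_iF_i(V\otimes V_\lambda)$. Hence $\Phi(x)K_c^\lambda$ is the image of a skein with a highest state at $e_c$. This operation preserves highest states at the other gates, so we may apply it to each gate in turn.

Finally, a skein with a highest state at $e_2$ is a sum of products of an element of $O_0$ with an entry $\langle\eta,g_1v_\lambda\rangle$. The image of such an entry is a multiple of $K_1^\lambda$.
\end{proof}

\subsection{A basis adapted to leading terms}

Grade the quantum torus by $\deg=\sum_e\langle\wt_e,2\rho^\vee\rangle$, where $e$ runs over all sides of all triangles. The \emph{\bf top term} and \emph{\bf bottom term} of an element are its components of greatest and least degree. We write $\deg f$ for the degree of the top term.

Let $\G$ be the balanced part of $\bigotimes_t\Phi(\A(t))$. Applying (Q1) inside each triangle gives $\LL\subset\bigotimes_t\LL(t)$. Every corner occurs in $\prod_vz_v^\rho$, so by Lemma~\ref{lem:triangleiso} each graded component of an element of $\LL$ lies in the localisation $\G[z^{-1}]$ at all the $z_v^\rho$.

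The algebra $\A$ has a basis of \emph{\bf spin networks}. These are skeins on the dual graph of the triangulation, with a simple colour on each edge and an invariant tensor in each triangle. In the quantum trace of a spin network, the top term is obtained by taking highest states on all sides. Up to a unit, it is therefore the tensor product of the invariants, viewed as elements of the $\A(t)$. So the top terms of a basis of spin networks form a basis of $\G$.

In particular, $\Tr$ is injective on $\A$. By Lemma~\ref{lem:peripheral} the boundary arcs then $q$-commute with all homogeneous elements. Thus $\partial$ is an Ore set and the map $\E\to\LL$ is defined. For a family $\mu=(\mu_v)$ of weights indexed by the vertices, write $z^\mu=\prod_vz_v^{\mu_v}$, in a fixed order.

\begin{lemma}\label{lem:basis}
There are spin networks $s_b$ such that the elements $\Tr(s_b)z^\mu$ have the following properties.
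\begin{enumerate}
\item Their top terms are an $\bA$-basis of $\G[z^{-1}]$, and are linearly independent modulo $\hbar$.
\item They are the images of a basis of $\E$. Those with $\mu_v$ dominant at every boundary vertex are the images of a basis of $\A\otimes_{Z^W}Z$.
\item If $\Sigma$ has no boundary, their bottom terms are linearly independent modulo $\hbar$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weight spaces of $\CC[(G/N)^3]^G$ embed in $\CC[N]$ as spans of subsets of the dual canonical basis \cite{BZ01}. For two of the corners, multiplication by $K_c^{\varpi_i}$ is an inclusion of such subspaces. For the third it is multiplication by $\Delta_{\varpi_i}$, which preserves the dual canonical basis \cite{Kimura}.

We obtain a basis of $\A(t)/\hbar$ which is stable, up to scalars, under multiplication by the primes $K_c^{\varpi_i}$. If one of these primes divides a basis element, the quotient is then again a basis element.

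The balanced tensor products of these elements are a basis of $\G/\hbar$. Call one of them \emph{reduced} if it is divisible by no $z_v^{\varpi_i}$. Different $z_v^{\varpi_i}$ involve disjoint sets of primes. So each basis element is uniquely of the form $bz^\mu$, with $b$ reduced and every $\mu_v$ dominant. For each reduced $b$, choose a spin network $s_b$ whose top term lifts $b$.

The weight spaces of $\G$ have finite rank. By Nakayama's lemma, the top terms of the $\Tr(s_b)z^\mu$ with $\mu$ dominant are a basis of $\G$. Localising gives part 1.

By Lemma~\ref{lem:peripheral}, these are also, up to units, the top terms of the skeins
\[
s_b\prod_va_v^{\mu_v}\prod_p\gamma_{p,V_{\mu_p}},
\]
where $v$ runs over boundary vertices and $p$ over punctures. By induction on degree, these skeins are a basis of $\A$. This gives part 2.

If there is no boundary, the bottom term of a spin network is obtained by taking lowest states on all sides. At $q=1$, replacing highest states by lowest states amounts to exchanging our two descriptions of $\widetilde\cP_t$. It is therefore injective on $\G/\hbar$, and multiplicative up to non-zero scalars depending on the weights. It sends $z_p^\lambda$ to a multiple of $z_p^{w_0\lambda}$. So the bottom terms with $\mu$ antidominant are independent. Multiplying by a monomial gives part 3.
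\end{proof}

Thus $\E\to\LL$ is injective, and remains so modulo $\hbar$. We identify $\E$ with its image, and refer to the $\Tr(s_b)z^\mu$ as \emph{\bf basis elements}.

Given $f\in\LL$, part 1 allows us to subtract basis elements so as to cancel top terms, one degree at a time. This produces a unique formal expansion
\begin{equation}\label{eq:expansion}
f=\sum_xc_x(f)\,x,
\end{equation}
where $x$ runs over the basis elements and each $c_x:\LL\to\bA$ is linear. The degrees which occur are bounded above, and there are finitely many terms in each degree. We must show that the degrees are also bounded below.

When $\Sigma$ has at least two vertices, $W^n$ fixes each $\Tr(s_b)$ by Theorem~\ref{thm:trace}. By (Q3) it fixes the $z_v^\mu$ at boundary vertices and acts on the $z_p^\mu$ through its action on weights. So it permutes the basis elements. By \eqref{eq:expansion}, every class in $\frac1D\Lambda/\Lambda$ which occurs in $\LL$ occurs in $\E$. Hence $W^n$ preserves $\LL$.

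\subsection{The classical limit}

At $q=1$, skeins are functions on twisted local systems, meaning local systems on the unit tangent bundle with monodromy $\bar w_0^2$ around the fibre. A trivialisation of the tangent bundle identifies these with ordinary local systems.

Let $\R$ be the variety of such local systems, trivialised at a base point and equipped with a point of $G/N$ at each gate. It is a product of copies of $G$ and $G/N$. We have $\A/\hbar=\CC[\R]^G$, which is factorial. Using the monodromies around the punctures, put
\[
\widetilde\R=\R\times_{(T/W)^n}T^n.
\]
A superscript $\times$ will denote the open subset where the $a_v^\rho$ do not vanish, that is, where consecutive boundary flags are opposite. Then $\E/\hbar=\CC[\widetilde\R^\times]^G$.

Let $\F$ be the variety of points of $\R^\times$ with an invariant flag at each puncture. It is proper over $\R^\times$ and it maps to $\cP_\Sigma$. It agrees with $\widetilde\R^\times$ where the monodromies are regular semisimple.

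The locus in $\F/G$ where the flags along every edge are opposite is the quotient of $\prod_t\widetilde\cP_t$ by one copy of $T$ for each interior edge. The torus of our chart is a dense open subset of this locus, and $\Tr$ at $q=1$ is restriction to it. The $z_p^\mu$ are the eigenvalues of the monodromies, which are therefore generically regular semisimple on this torus.

\begin{lemma}\label{lem:classical}
The variety $\widetilde\R$ is normal and irreducible, and $\LL^\cl=\E/\hbar$.
\end{lemma}

\begin{proof}
The map $T\to T/W$ is finite and flat \cite{Steinberg}, so $\widetilde\R$ is Cohen--Macaulay. It is enough to prove normality away from codimension two.

The variety $G\times_{T/W}T$ is normal, since it is Cohen--Macaulay and is smooth over the regular elements, whose complement has codimension three \cite{Steinberg}. Consider the map $\R\times G^n\to G^n$ given by conjugates of the monodromies. Wherever it is smooth, $\widetilde\R$ is normal.

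If $\Sigma$ has boundary, this map is smooth everywhere, because the loops around the punctures are part of a free generating set. If not, the cokernel of its differential is dual to the space of flat sections of the adjoint bundle, by Poincar\'e duality. In this case $\R\cong G^m$ with $m\geq2$. A representation with a non-zero flat section lies in the centraliser $H$ of a non-zero element of $\mathfrak g$. There are finitely many such $H$ up to conjugacy, and each contributes a locus of codimension at least $(m-1)\dim G/H\geq2$.

So $\widetilde\R$ is normal. It is connected because $G$ is connected and $\E/\hbar$ is a domain.

Now let $f\in\LL^\cl$ be homogeneous for $\frac1D\Lambda/\Lambda$. It defines a $G$-invariant rational function on $\widetilde\R^\times$. By Theorem~\ref{thm:GS}(6), $f^D$ is regular on $\F$. By properness, $f$ is integral over $\CC[\R^\times]$. By normality, $f$ is regular on $\widetilde\R^\times$.
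\end{proof}

In the presence of boundary we also need to control poles along the boundary arcs. Let $\LL^+\subset\LL$ be the subalgebra of elements which, for each gate $e$, lie in
\[
\B_e\otimes\bigotimes_{t'\neq t}\LL(t'),
\]
where $t$ is the triangle containing $e$. It is saturated. By Lemma~\ref{lem:triangleiso} it contains $\A$. It contains $Z$ too, since the only corner of $t$ which can lie at a puncture is the one opposite to $e$. By the same lemma, any element of $\LL$ is moved into $\LL^+$ by a high power of $\prod_va_v^\rho$.

\begin{lemma}\label{lem:poles}
Suppose that $\Sigma$ has boundary. If $f\in\LL^\cl$ and all its $W^n$-translates lie in $\LL^+/\hbar$, then $f\in(\A/\hbar)\otimes_{Z^W}Z$.
\end{lemma}

\begin{proof}
We first show that $a_v^{\varpi_i}$ is prime in $\A/\hbar$. Any factor of it is a unit of $\LL^\cl$, so it is a multiple of a monomial which pairs to zero with the mutable vectors. In particular it equals its top term. As the $K_c^{\varpi_i}$ are prime, it is proportional to $\prod_cK_c^{\mu_c}$, where $\mu_c\in\{0,\varpi_i\}$ for the corners at $v$ and $\mu_c=0$ for the others.

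Consider an interior edge. Let $c,c'$ be the two corners adjacent to it at one end, and $r,r'$ those at the other, with $c$ and $r$ in the same triangle. Balancing and Lemma~\ref{lem:Kcomm} give, respectively,
\[
\mu_c+\mu_r^*=\mu_{c'}+\mu_{r'}^*
\qquad\text{and}\qquad
\mu_c-\mu_r^*=\mu_{c'}-\mu_{r'}^*.
\]
Hence $\mu_c$ is constant around $v$, and the factor is trivial or associate to $a_v^{\varpi_i}$. Since $G$ is connected and has no characters, $a_v^{\varpi_i}$ cuts out an irreducible divisor in $\R$. The components of its preimage in $\widetilde\R$ form a single $W^n$-orbit.

Let $e$ be the gate to the left of $v$, and let $t$ be its triangle. Enlarging $\widetilde\cP_t$ to the spectrum $B\times T$ of $\B_e/\hbar$ drops the condition that the flags at the ends of $e$ be opposite. After gluing and restricting to regular semisimple monodromies, we get a larger open subset of $\widetilde\R/G$. On it $a_v^{\varpi_i}$ is a unit times $\Delta_{\varpi_i}$. The eigenvalues $z_p^\mu$ remain independent on the zero locus of this minor, so the open subset meets one of the components above.

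All translates of $f$ are regular on this open subset. So $f$ has no pole along any of the components. By Lemma~\ref{lem:classical}, $f$ is regular on $\widetilde\R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Only surjectivity remains. Take $f\in\LL$, which we may multiply by a unit of $\E$. We will find a saturated submodule $M\subset\LL$ containing $f$, and a set $\mathbf M\subset M$ of basis elements, such that
\begin{enumerate}[label=(\roman*)]
\item the degrees of the elements of $\mathbf M$ are bounded below, and
\item $\mathbf M$ spans $M$ modulo $\hbar$.
\end{enumerate}
Then $M=\bA\mathbf M+\hbar^jM$ for every $j$. For $x\notin\mathbf M$, the coefficient $c_x(f)$ is therefore divisible by every power of $\hbar$, so it vanishes. By (i) the expansion \eqref{eq:expansion} is finite, and $f\in\E$.

\medskip\noindent\textbf{Case 1: $\Sigma$ has no boundary.}
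Choose $m$ such that all graded components of $f$ have degree in $[-m,m]$. Let $M$ consist of all elements of $\LL$ with this property, and let $\mathbf M$ be the set of basis elements in $M$. Then (i) is clear.

By Lemma~\ref{lem:classical}, the classical limit of an element of $M$ is a finite combination of the limits of basis elements. By parts 1 and 3 of Lemma~\ref{lem:basis}, neither top nor bottom terms can cancel in this combination. So each basis element which occurs belongs to $\mathbf M$. This proves (ii).

\medskip\noindent\textbf{Case 2: $\Sigma$ has boundary.}
After multiplying by boundary arcs, we may assume that $wf\in\LL^+$ for every $w\in W^n$. Choose $m$ such that $\deg(wf)\leq m$ for every $w$, and put
\[
M=\{h\in\LL\mid wh\in\LL^+\text{ and }\deg(wh)\leq m\text{ for all }w\in W^n\}.
\]
Let $\mathbf M$ consist of the basis elements $x=\Tr(s_b)z^\mu$ such that $\mu_v$ is dominant at each boundary vertex and $\deg(wx)\leq m$ for all $w$.

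The longest element $w_0\in W^n$ negates the degree of each $z_p^{\mu_p}$, while the other factors of such an $x$ have non-negative degree. Hence $\deg x+\deg(w_0x)\geq0$, so $\deg x\geq-m$. This proves (i).

By Lemma~\ref{lem:poles} and Lemma~\ref{lem:basis}(2), the classical limit of an element of $M$ is a combination of basis elements with $\mu_v$ dominant on the boundary. The group $W^n$ permutes these, and their top terms are independent. So each one which occurs satisfies $\deg(wx)\leq m$ for all $w$. This proves (ii).
\end{proof}

\subsection{Weyl group invariants}

The group $W^n$ acts on $\E$ through $Z$. When $\Sigma$ has at least two vertices, we saw after \eqref{eq:expansion} that this is the action of Theorem~\ref{thm:GS}(5). For a once-punctured surface without boundary, Theorem~\ref{thm:main} provides an action of $W$ on $\LL$ which quantises the change of flag at the puncture, and we use this one.

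\begin{corollary}\label{cor:invariants}
For every marked surface, the quantum trace induces an isomorphism
\[
\A(\Sigma)[\partial^{-1}]\cong\LL(\Sigma)^{W^n}.
\]
If $\Sigma$ has no boundary, the left side is $\SkAlg_G(\Sigma)$, and the isomorphism restricts to
\[
\SkAlg_{G_\ad}(\Sigma)\cong O_q(\mathcal X_{G_\ad,\Sigma})^{W^n},
\]
where $O_q(\mathcal X_{G_\ad,\Sigma})$ is the quantum universal Laurent ring with integer exponents.
\end{corollary}

\begin{proof}
By the proof of Lemma~\ref{lem:basis}, $\A[\partial^{-1}]$ is free over $Z^W$. It is therefore the ring of invariants of $\E$, and the first claim follows from Theorem~\ref{thm:main}.

The skein algebra of $G_\ad$ is spanned by the spin networks whose colours all lie in $Q$. The quantum trace preserves the classes of the edge weights modulo $Q$. By \eqref{eq:lattice}, the part of $\LL$ in which all these classes vanish is the part with integer exponents.
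\end{proof}

\begin{remark}
If $\Sigma$ has no punctures, then $\R^\times/G\to\cP_\Sigma$ is the ensemble map of \cite{GS}, and $\LL(\Sigma)$ is the associated quantum upper cluster algebra with invertible frozen variables. Theorem~\ref{thm:main} identifies it with the internal skein algebra of the surface with a Weyl defect along each boundary arc. For $\SL_3$ and the triangle, this is the comparison made in \cite[\S5]{BGJV}.
\end{remark}

\end{document}
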